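\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\DI}{\mathrm{DI}}
\newcommand{\Sing}{\mathrm{Sing}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Translates of fractal measures and Dirichlet's theorem]{Dirichlet's theorem for translates of fractal measures: the sharp dimension threshold}
\author{Claude}
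\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be any probability measure on $M_{m,n}(\R)$ of packing dimension greater than $mn-\frac{mn}{m+n}$. We show that for all but countably many translates and dilates of $\mu$, the Dirichlet improvable matrices form a null set. For $mn>1$ the threshold is optimal, and countably many exceptions do occur. The proof uses entropy and a rigidity theorem for random measures on the space of lattices.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dirichlet's theorem}
Let $M_{m,n}$ be the space of real $m\times n$ matrices and let $\|\cdot\|$ be the sup norm. For $0<\sigma<1$, write $Y\in\DI_\sigma$ if for every large real $t$ there are $q\in\Z^n\setminus\{0\}$ and $p\in\Z^m$ with
\[
\|Yq+p\|\le\sigma t^{-n}\quad\text{and}\quad\|q\|\le\sigma t^m .
\]
Dirichlet's theorem (DT) says that this system is always solvable when $\sigma=1$. One says that DT can be improved for $Y$ if $Y\in\DI=\bigcup_{\sigma<1}\DI_\sigma$, and that $Y$ is singular if $Y\in\Sing=\bigcup_{\sigma<1}\DI_\sigma\cap\bigcap_{\sigma<1}\DI_\sigma$, that is, if $Y$ lies in every $\DI_\sigma$.

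The set $\DI$ is Lebesgue null \cite{DS}. For friendly measures, Kleinbock and Weiss \cite{KW} proved that $\DI_\sigma$ is null when $\sigma$ is small. Shi reached all $\sigma<1$ for measures of \emph{local maximal dimension}. These satisfy $\mu(B_{\delta s}(Y))\ll_\epsilon\delta^{mn-\epsilon}\mu(B_s(Y))$ for all $\epsilon>0$, $0<\delta<1$ and small $s$. (His matrices are the transposes of ours.)

\begin{theorem}[\cite{Shi}]\label{shi}
If a probability measure $\mu$ on $[0,1]^m\subset M_{m,1}$ is Federer and has local maximal dimension, then $\mu(\DI)=0$.
\end{theorem}

Kleinbock and Mirzadeh \cite{KM} later showed that $\dim_H\DI_\sigma<mn$ for all $\sigma<1$. So Theorem \ref{shi} holds for all $m,n$ and all measures of full Hausdorff dimension. Below full dimension, the results that we know of for all $\sigma<1$ require special structure. They concern, for example, analytic curves \cite{Sh}, measures invariant under an endomorphism \cite{EFS}, and self-similar measures \cite{SW,BHZ}.

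\subsection{Nonimprovability of DT below maximal dimension}
We assume nothing about the measure except a lower bound on its packing dimension
\[
\dim_P\mu=\inf\{\dim_PE:\mu(E)>0\}=\operatorname*{ess\,inf}_Y\ \limsup_{s\to0}\frac{\log\mu(B_s(Y))}{\log s};
\]
see \cite[Chapter 10]{Fa}. Put
\[
\kappa=\frac{mn}{m+n}.
\]
Call $(r,A)\in(0,\infty)\times M_{m,n}$ \emph{exceptional} for $\mu$ if $\mu\{Y:rY+A\in\DI\}>0$.

\begin{theorem}\label{main}
Let $\mu$ be a Borel probability measure on $M_{m,n}$. If $\dim_P\mu>mn-\kappa$, then $\mu$ has at most countably many exceptional pairs. If $\dim_P\mu=mn$, it has none.
\end{theorem}

The new assertion is the first one. The second contains Theorem \ref{shi} and is, for Hausdorff dimension, the result of \cite{KM}. Both thresholds are exact, and countability cannot be strengthened.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item If $mn>1$, there are a probability measure $\mu$ with $\dim_P\mu=mn-\kappa$ and an uncountable set $\mathcal A\subset M_{m,n}$ such that $\operatorname{supp}\mu+\mathcal A\subset\Sing$.
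\item For every countable $\mathcal A\subset M_{m,n}$ and every $\delta<mn$ there is a probability measure $\mu$ with $\dim_P\mu>\delta$ and $\operatorname{supp}\mu+\mathcal A\subset\DI$.
\end{enumerate}
\end{theorem}

For $m=n=1$ we do not know whether the threshold $1/2$ in Theorem \ref{main} can be lowered; see however Remark \ref{fold}.

Behind the countability is a uniform statement about finitely many translates.

\begin{theorem}\label{inter}
For every $\sigma<1$ and $\epsilon>0$ there is $N$ such that
\[
\dim_P\bigcap_{i=1}^N(\DI_\sigma-A_i)\le mn-\kappa+\epsilon
\]
whenever $A_1,\dots,A_N$ are distinct modulo integer matrices.
\end{theorem}

For rational $A_i$ the intersection contains $\Sing$, and $\dim_H\Sing=mn-\kappa$ when $mn>1$ \cite{KKLM,DFSU}. So for $mn>1$ the number $mn-\kappa$ in Theorem \ref{inter} is optimal for every $\sigma$, for both Hausdorff and packing dimension. Our proof gives no effective value of $N$.

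\subsection{Examples of fractal measures}
Theorem \ref{main} and Fubini's theorem give many measures without exceptional pairs.

\begin{corollary}\label{conv}
If $\dim_P\mu>mn-\kappa$ and $\lambda$ is any probability measure without atoms, then $\mu*\lambda$ has no exceptional pair. In particular $(\mu*\lambda)(\DI)=0$.
\end{corollary}

Take integers $l_k\ge2$ with $\log l_k=o(\log(l_1\cdots l_k))$ and arbitrary nonempty sets $S_k\subset\{0,\dots,l_k-1\}^{mn}$. Let $\mu$ be the law of $\sum_k\xi_k/(l_1\cdots l_k)$, where the $\xi_k$ are independent and uniform on $S_k$. A ball of radius $(l_1\cdots l_k)^{-1}$ has mass $\ll(\#S_1\cdots\#S_k)^{-1}$, so
\[
\dim_P\mu\ge\delta:=\limsup_{k\to\infty}\frac{\log(\#S_1\cdots\#S_k)}{\log(l_1\cdots l_k)} .
\]
Suppose $\delta>mn-\kappa$. A sufficiently sparse infinite set of terms with $\#S_k\ge2$ can be split off without changing $\delta$, and the law of their sum has no atoms. Hence $\mu(\DI)=0$.

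The example in \cite{Shi} has $m=n=1$ and $l_k=2k+1$, and keeps $2k$ subintervals at stage $k$. We see that keeping any $\lceil k^{0.51}\rceil$ of them is enough.

\subsection{Method of proof}
Let $d=m+n$, $G=SL(d,\R)$ and $\Gamma=SL(d,\Z)$. Let $X=G/\Gamma$ be the space of unimodular lattices, with Haar probability measure $m_X$. Put
\[
u(Y)=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix},\qquad a_t=\begin{pmatrix}t^nI_m&0\\0&t^{-m}I_n\end{pmatrix},\qquad a=a_2 .
\]
For $f\in C_c(X)$ write $f_T(x)=\frac1T\sum_{k=0}^{T-1}f(a^kx)$. Theorem \ref{main} follows from a statement about arbitrary base points.

\begin{theorem}\label{dyn}
Let $0\le\tau<1$ and $\dim_P\mu\ge mn-\tau\kappa$. For every $z\in X$ outside a countable set, which is empty if $\tau=0$, and for $\mu$-almost every $Y$,
\[
\limsup_{T\to\infty}f_T(u(Y)z)\ge(1-\tau)\,m_X(f)\quad\text{for all nonnegative }f\in C_c(X).
\]
In particular $\{a^ku(Y)z:k\ge0\}$ is dense in $X$.
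\end{theorem}

Uniqueness of the measure of maximal entropy, which is the tool in \cite{Shi}, is not available here. Instead we move $N$ lattices simultaneously by the digits of one matrix $Y$. As $N\to\infty$ this produces a stationary process of measures on $X$, driven by a CP-chain in the sense of Furstenberg \cite{Fu}; compare Hochman and Shmerkin \cite{HS}.

In Section \ref{rigid} we show that these measures average to $m_X$, provided that they have no atoms and the digits lose less than $\kappa$ of their maximal entropy. The argument adapts the exponential drift of Benoist and Quint \cite{BQ} to digits that are not independent. Good times are selected as in \cite{Li,EM}, and Ratner's theorem finishes the proof.

In Sections \ref{height} and \ref{equi} we show that creating an atom, in $X$ or at infinity, also costs entropy $\kappa$. For this we extend the height function of \cite{EMM,KKLM} to pairs of lattices without weakening its exponent.

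\section{Preliminaries}

\subsection{Notation}
Let $b=2^d$, so that $au(Y)a^{-1}=u(bY)$. From now on logarithms and entropies are to base $b$. Put $J=[0,1]^{mn}$ and $\mathcal D=\{0,\dots,b-1\}^{mn}$, both inside $M_{m,n}$. The one-point compactification of $X$ is $\overline X$, and $G$ fixes its point at infinity. We write $\mathcal P(\cdot)$ for a space of probability measures. We will use
\begin{equation}\label{kap}
\kappa<\min(m,n),\qquad2\kappa\le\max(m,n).
\end{equation}

The Lie algebra of $G$ is $\g=\g_-\oplus\g_0\oplus\g_+$, where $\Ad a$ acts by $b^{-1}$, $1$ and $b$. We write $v=v^-+v^0+v^+$ and identify $\g_+$ with $M_{m,n}$ and $\g_-$ with $M_{n,m}$. The $\g_+$-component of $\Ad(u(Y))v$ is
\[
V_v(Y)=v^++[Y,v^0]+\tfrac12[Y,[Y,v^-]].
\]

\begin{definition}
Lattices $z_1,\dots,z_N$ are \emph{$\eta$-separated} if none has a nonzero vector of norm less than $\eta$, and $z_j\ne\exp(v)z_i$ whenever $i\ne j$ and $\|v\|<\eta$.
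\end{definition}

\subsection{Two algebraic lemmas}

\begin{lemma}\label{rank}
Let $0\ne\xi=\diag(A,B)\in\g_0$. The rank of $\ad\xi$ on $\g_+$ is at least $\min(m,n)$. It is at least $\max(m,n)$ if neither $A$ nor $B$ is scalar.
\end{lemma}

\begin{proof}
The map is $Y\mapsto AY-YB$. Triangularizing $B$ over $\mathbb C$, with eigenvalues $\beta_1,\dots,\beta_n$, shows that the rank is at least $\sum_j\operatorname{rank}(A-\beta_j)$. This is at least $n$ if $A$ is not scalar. Symmetrically, the rank is at least $m$ if $B$ is not scalar. If both are scalar, the scalars differ because $\xi$ is nonzero and traceless, and the map is invertible.
\end{proof}

A subspace $\mathfrak l\subset\g$ is \emph{graded} if it is $\Ad a$-invariant. It is \emph{balanced} if moreover $\mathfrak l_\pm=\mathfrak l\cap\g_\pm$ have equal dimensions.

\begin{lemma}\label{subalg}
If $\mathfrak n$ is a balanced subalgebra and $\mathfrak n_+$ has codimension $c<\kappa$ in $\g_+$, then $\mathfrak n=\g$.
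\end{lemma}

\begin{proof}
Since $\g_+$ and $\g_-$ generate $\g$, it suffices to exclude $c>0$. The orthogonal complement $\mathfrak n^\perp$ for the trace form is an $\mathfrak n$-module, and $\dim(\mathfrak n^\perp\cap\g_\pm)=c$. Take $0\ne C\in\mathfrak n^\perp\cap\g_-$.

The subspaces $\{YC=0\}$ and $\{CY=0\}$ of $\g_+$ have codimension at least $\min(m,n)>c$. So some $Y\in\mathfrak n_+$ lies in neither. Then $\xi=[Y,C]=\diag(YC,-CY)$ lies in $\mathfrak n^\perp$. Its blocks are nonzero and traceless, hence not scalar. By Lemma \ref{rank} and \eqref{kap}, $\ad\xi$ has rank at least $2\kappa$ on $\g_+$. But it maps $\mathfrak n_+$ into $\mathfrak n^\perp\cap\g_+$, so this rank is at most $2c$.
\end{proof}

\section{Height functions and non-escape of mass}\label{height}

\subsection{Integral estimates}
Let $\gamma_i=\min(in,(d-i)m)/d$ for $0\le i\le d$. This sequence is concave, and $\gamma_1+\gamma_{d-1}=1$. Let $|\cdot|$ be the Euclidean norm on $\bigwedge\R^d$. By \cite[Proposition 3.1 and Lemma 3.5]{KKLM}, for $L\ge2$, $0<i<d$ and nonzero decomposable $w\in\bigwedge^i\R^d$,
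\begin{equation}\label{kklm}
\int_J|a^Lu(Y)w|^{-\kappa/\gamma_i}\,dY\ll L\,b^{-\kappa L}|w|^{-\kappa/\gamma_i}.
\end{equation}
We need a counterpart for the adjoint representation.

\begin{lemma}\label{adj}
For $0<s<\kappa$ and $0\ne v\in\g$,
\[
\int_J\|V_v(Y)\|^{-s}\,dY\ll_s\|v\|^{-s}.
\]
In particular the zero set of $V_v$ in $J$ has Hausdorff dimension at most $mn-\kappa$.
\end{lemma}

\begin{proof}
Let $\|v\|=1$. If $\|v^0\|+\|v^-\|$ is small enough, then $\|V_v\|\ge1/2$ on $J$. So assume $\|v^0\|+\|v^-\|\gg1$. Put $\xi(Y)=v^0+[Y,v^-]$. On any fixed cube $J'$,
\begin{equation}\label{xi}
\int_{J'}\|\xi(Y)\|^{-2s}\,dY\ll1 .
\end{equation}
Indeed, either $v^-$ is so small that $\|\xi\|\gg1$ on $J'$, or $\|v^-\|\gg1$. In the second case the map $Y\mapsto[Y,v^-]=\diag(Yv^-,-v^-Y)$ has $\max(m,n)>2s$ singular values that are $\gg1$.

Let $Y\in J$ and $r=\|\xi(Y)\|>0$. Then
\[
r^{-2}V_v(Y+rZ)=r^{-2}V_v(Y)+[Z,\xi(Y)/r]+\tfrac12[Z,[Z,v^-]].
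\]
By Lemma \ref{rank} and compactness, the linear part in $Z$ has a minor of order $k=\min(m,n)$ with absolute value $\gg1$. Apply the inverse function theorem. On a ball $\|Z\|\le c$ of fixed radius, $k$ entries of this map and $mn-k$ entries of $Z$ form a uniformly bi-Lipschitz coordinate system. Since $s<k$, the mean of $\|V_v\|^{-s}$ over $B_{cr}(Y)$ is $\ll r^{-2s}$.

For small $c$ we have $\|\xi\|\le2r$ on $B_{cr}(Y)$. Hence
\[
\int_{B_{cr}(Y)}\|V_v\|^{-s}\ll\int_{B_{cr}(Y)}\|\xi\|^{-2s}.
\]
By Besicovitch's theorem, almost all of $J$ is covered by such balls with bounded overlap. So \eqref{xi} gives the estimate.

It follows that the $\eta$-neighborhood in $J$ of the zero set has volume $\ll_s\eta^s$ for every $s<\kappa$. This gives the last assertion.
\end{proof}

\subsection{A height function for pairs}

\begin{proposition}\label{marg}
For $0<s<\kappa$ there are $L\in\mathbb N$, $C>1$ and $\Phi:X^2\to[1,\infty]$ with the following properties.
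\begin{enumerate}
\item[(a)] $\Phi(gz,gz')\le C\Phi(z,z')$ for $g=(u(e)a)^{\pm1}$ and $e\in\mathcal D$.
\item[(b)] $\Phi(z,z')\to\infty$ as $(z,z')$ approaches the diagonal of $\overline X^2$.
\item[(c)] $\Phi(z,z')\le C\eta^{-C}$ if $z,z'$ are $\eta$-separated and $\eta\le1$.
\item[(d)] If $y$ runs through $b^{-L}\Z^{mn}\cap[0,1)^{mn}$, then
\[
b^{-mnL}\sum_y\Phi(a^Lu(y)z,a^Lu(y)z')\le\tfrac12b^{-sL}\Phi(z,z')+C.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $s<s_1<\kappa$. We will choose $L$, then $\epsilon_1$, then $\epsilon_2$. Represent each primitive subgroup of $z$ of rank $0<i<d$ by the wedge product $w$ of a basis, up to sign. To these $w$, and to all $v\in\g$ with $z'=\exp(v)z$, give the weights
\[
\phi(w)=\bigl(\epsilon_1^{i(d-i)}/|w|\bigr)^{1/\gamma_i},\qquad\phi(v)=\epsilon_2/\|v\|.
\]
Let $F=F(z,z')$ be the supremum of $1$ and all these weights, and put $\Phi=F^{s_1}$.

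Applying $g\in G$ multiplies each weight by a factor that is bounded locally uniformly in $g$, independently of $\epsilon_1$ and $\epsilon_2$. This gives (a). Mahler's criterion gives (b). Minkowski's theorem gives $|w|\gg\eta^i$ in the setting of (c), and (c) follows.

For (d) we may assume $z\ne z'$, so that $F<\infty$. Let $M\ge1$ bound the factors just mentioned for $g\in a^Lu(J)$, and put $M_1=b^LM$. Call $w$ or $v$ \emph{dominant} if its weight is at least $F/M_1$. We claim that there is at most one dominant $w$ of each rank, and at most one dominant $v$.

Every primitive subgroup of rank $i$, including $i=0$ and $i=d$, has covolume
\begin{equation}\label{covol}
|w|\ge\epsilon_1^{i(d-i)}F^{-\gamma_i}.
\end{equation}
Suppose $w\ne w'$ are dominant of rank $i$, and let their intersection have rank $i-j$, where $j\ge1$. The product $|w||w'|$ is at least the product of the covolumes of the intersection and of the primitive hull of the sum \cite[Lemma 5.6]{EMM}. By \eqref{covol} and the concavity of $(\gamma_i)$,
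\[
\epsilon_1^{2i(d-i)}(M_1/F)^{2\gamma_i}\ge|w||w'|\ge\epsilon_1^{2i(d-i)-2j^2}F^{-2\gamma_i}.
\]
This is false if $\epsilon_1$ is small in terms of $M_1$.

Suppose $v\ne v'$ are dominant. For small $\epsilon_2$, the element $g=\exp(-v)\exp(v')$ is not the identity, preserves $z$, and satisfies $\|g-I\|\ll\epsilon_2M_1/F$. Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of $z$. Since $g-I$ is a nonzero endomorphism of $z$, Minkowski's second theorem and \eqref{covol} give
\[
\|g-I\|\gg\frac{\lambda_1}{\lambda_d}\gg\lambda_1\cdot(\lambda_1\cdots\lambda_{d-1})\ge\epsilon_1^{2(d-1)}F^{-\gamma_1-\gamma_{d-1}}=\frac{\epsilon_1^{2(d-1)}}F .
\]
This is false for small $\epsilon_2$, and the claim is proved.

After applying $a^Lu(Y)$ with $Y\in J$, all non-dominant weights are at most $b^{-L}F$. For the dominant $w$ use \eqref{kklm} and Jensen's inequality. For the dominant $v$ use Lemma \ref{adj} and $\|\Ad(a^Lu(Y))v\|\ge b^L\|V_v(Y)\|$. We get
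\[
\int_J\Phi(a^Lu(Y)z,a^Lu(Y)z')\,dY\ll L\,b^{-s_1L}\Phi(z,z')+1,
\]
with a constant independent of $L$, $\epsilon_1$ and $\epsilon_2$. Rounding $Y$ down to $y$ multiplies $a^Lu(Y)$ on the left by an element of $u(-J)$. This costs another such constant, so (d) holds for large $L$.
\end{proof}

\section{Diagonal actions and random measures}\label{rigid}

Let $(\omega_k)_{k\in\Z}$ be a stationary process with values in a compact metric space, realized on the sequence space $(\Omega,\PP)$. Put $\mathcal F_k=\sigma(\omega_j:j\le k)$. Let $e_k\in\mathcal D$ and $\nu_k\in\mathcal P(X)$ be obtained by applying fixed Borel maps to $\omega_k$. Put
\[
Y_k=\sum_{j\ge1}b^{-j}e_{k+j}\in J,
\]
and let $\mu_k$ be the conditional law of $Y_k$ given $\mathcal F_k$.

\begin{theorem}\label{rig}
Suppose that almost surely
\begin{enumerate}
\item[(i)] $\nu_k=u(e_k)a\,\nu_{k-1}$ for all $k$;
\item[(ii)] $\nu_0$ has no atoms;
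\item[(iii)] $\mu_0$ vanishes on all Borel sets of Hausdorff dimension at most $mn-\kappa$.
\end{enumerate}
Then $\E[u(Y_0)\nu_0]=m_X$.
\end{theorem}

\begin{proof}
Enlarge the probability space to $\widehat\Omega=\Omega\times X$ by choosing $z_0$ with law $\nu_0(\omega)$. Define $z_k$ for all $k\in\Z$ by $z_k=u(e_k)az_{k-1}$. By (i), the time shift $S$ is an invertible measure preserving map of $\widehat\Omega$. The points
\[
x_k=u(Y_k)z_k\quad\text{satisfy}\quad x_k=a^kx_0,
\]
and we must show that $x_0$ has law $m_X$.

The $\sigma$-algebras $\mathcal G_k=\mathcal F_k\vee\sigma(z_k)$ increase with $k$. Since $\nu_k$ is $\mathcal F_k$-measurable, the conditional law of $Y_k$ given $\mathcal G_k$ is still $\mu_k$. Let $\pi$ be the conditional law of $x_0$ given $\mathcal G_{-\infty}=\bigcap_k\mathcal G_k$, and put
\[
W=\{Y\in M_{m,n}:u(Y)\pi=\pi\}.
\]
Then $\pi\circ S=a\pi$ and $W\circ S=bW$. We prove in four steps that $\pi=m_X$ almost surely.

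\medskip\noindent
\textbf{Step one}: Asymptotic independence. We claim that almost surely, for all $\varphi\in C_0(J\times X)$,
\begin{equation}\label{indep}
\int\varphi(Y,a^\ell u(Y)z_{-\ell})\,d\mu_{-\ell}(Y)-\int\varphi\,d(\mu_{-\ell}\times\pi)\longrightarrow0\qquad(\ell\to\infty).
\end{equation}
By separability it suffices to treat one function $\varphi(Y,x)=h(Y)f(x)$, with $h$ Lipschitz and $|h|,|f|\le1$. The difference in \eqref{indep} is then
\[
\E\bigl[h(Y_{-\ell})(f(x_0)-\pi(f))\bigm|\mathcal G_{-\ell}\bigr].
\]
Put $\Delta_p=\sup_{i\le-p}|\E[f(x_0)|\mathcal G_i]-\pi(f)|$. By the reversed martingale theorem, $\Delta_p\to0$ almost surely.

The variable $h(Y_{-\ell})$ is within $O(b^{-r})$ of a $\mathcal G_{r-\ell}$-measurable one. So for $\ell\ge p+r$ the difference is at most $O(b^{-r})+\E[\Delta_p|\mathcal G_{-\ell}]$ in absolute value. As $\ell\to\infty$ the last term tends to $\E[\Delta_p|\mathcal G_{-\infty}]$. Letting $p,r\to\infty$ proves \eqref{indep}.

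\medskip\noindent
\textbf{Step two}: Choice of points and times. Suppose that the invariant event $I=\{W=\{0\}\}$ has positive probability. We derive a contradiction in this step and the next.

By the theorems of Lusin and Egorov, there is a compact set $\Omega_1\subset I$, of relative measure as close to $1$ as we wish, on which
\begin{itemize}
\item $\mu_0$ and $\pi$ are continuous;
\item (iii) holds;
\item the convergence \eqref{indep} is uniform for each $\varphi$.
\end{itemize}
Apply the maximal ergodic theorem to $S$ and $S^{-1}$. We obtain a set $\Omega_2\subset I$ of positive measure with the following property. For each $\hat\omega\in\Omega_2$, and each finite interval of integers containing $0$, at least $99\%$ of the $k$ in that interval satisfy $S^k\hat\omega\in\Omega_1$. We may assume that $x_0$ stays in a compact set on $\Omega_2$.

Choose $z_0$ and $z_0'$ independently with law $\nu_0(\omega)$. The process $(x_k,x_k')$ is stationary. So almost surely $(x_0,x_0')$ is recurrent under both $a$ and $a^{-1}$. By (ii), for every large integer $p$ there is such a recurrent pair with $\hat\omega=(\omega,z_0)$ and $\hat\omega'=(\omega,z_0')$ in $\Omega_2$ and
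\[
x_0'=\exp(v)x_0,\qquad0<\|v\|\le b^{-p}.
\]
If $v^+=0$ or $v^-=0$, recurrence gives $x_0'=\exp(v^0)x_0$, and local injectivity gives $v=v^0$. So either $v^+$ and $v^-$ are both nonzero, or $v=v^0$.

Put
\[
\ell(j)=\bigl\lfloor-\log\max(b^{-j}\|v^-\|,\|v^0\|)\bigr\rfloor .
\]
This function is nondecreasing, so $j\mapsto j+\ell(j)$ is injective. If $v^\pm\ne0$, let $t_+$ be the largest integer with $b^{t_+}\|v^+\|\le1$, and let $t_-$ be the smallest integer with $b^{-t_-}\|v^-\|\le1$. Then $\ell(j)\le j-t_-$. If $v=v^0$, let $t_\pm=\pm\ell(0)$.

In both cases $t_-\le-p$ and $t_+\ge p$. Moreover, every integer $j$ with
\[
\tfrac14(t_+-t_-)\le j-t_-\le\tfrac12(t_+-t_-)
\]
satisfies $\ell(j)\ge p/2$ and $j+\ell(j)\le t_+$. These $j$ make up about a quarter of $[t_-,t_+]$. By the choice of $\Omega_2$, one of them satisfies, with $\ell=\ell(j)$ and $t=j+\ell$,
\begin{equation}\label{good}
S^j\hat\omega,\ S^t\hat\omega,\ S^t\hat\omega'\in\Omega_1.
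\end{equation}

\medskip\noindent
\textbf{Step three}: Drift. We have
\[
z_j'=\exp(b^{-\ell}w)z_j,\qquad w=\Ad(u(-Y_j))\bigl(b^{\ell-j}v^-+b^\ell v^0+b^tv^+\bigr).
\]
Here $\|b^tv^+\|\le1$ and $b^{-1}\le\|b^{\ell-j}v^-+b^\ell v^0\|\le1$. So $w$ lies in a compact subset of $\g\setminus\g_+$ that does not depend on $p$. Uniformly for $Y\in J$,
\begin{equation}\label{drift}
a^\ell u(Y)z_j'=\exp\bigl(V_w(Y)+O(b^{-\ell})\bigr)\,a^\ell u(Y)z_j .
\end{equation}

Let $p\to\infty$ along a subsequence such that $w\to w_*\notin\g_+$ and the three points in \eqref{good} converge. Then
\[
\mu_j\to\lambda,\qquad\pi(S^t\hat\omega)\to\pi_*,\qquad\pi(S^t\hat\omega')\to\pi_*'.
\]
The limits are values of $\mu_0$ and $\pi$ on $\Omega_1$. So $\lambda$ satisfies (iii), and no $u(Y)$ with $Y\ne0$ preserves $\pi_*$.

Let $Y$ have law $\mu_j$. By the uniformity in \eqref{indep}, the laws of $(Y,a^\ell u(Y)z_j)$ and $(Y,a^\ell u(Y)z_j')$ tend to $\lambda\times\pi_*$ and $\lambda\times\pi_*'$. Together with \eqref{drift}, this gives
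\[
u(V_{w_*}(Y))\pi_*=\pi_*'\quad\text{for $\lambda$-almost every }Y.
\]
Hence $V_{w_*}$ equals a constant $B\in\g_+$ almost everywhere. Thus $\lambda$ is carried by the zero set of $V_{w_*-B}$, and $w_*-B\ne0$. This contradicts Lemma \ref{adj} and (iii).

So $W\ne\{0\}$ almost surely. The finite function $\inf\{\|Y\|:0\ne Y\in W\}$ is multiplied by $b$ under $S$, and therefore vanishes almost surely. Hence the identity component $W^\circ$ of the closed group $W$ is a nonzero subspace of $\g_+$, and $W^\circ\circ S=W^\circ$.

\medskip\noindent
\textbf{Step four}: Conclusion. For $x=g\Gamma$, call a subspace of $\g$ \emph{$x$-rational} if it is spanned by vectors of the lattice $\Ad(g)\mathfrak{sl}_d(\Z)$. Let $\mathfrak l$ be the smallest $x_0$-rational subspace containing $W^\circ$. Its normalizer $\mathfrak n=\{\xi:[\xi,\mathfrak l]\subset\mathfrak l\}$ is an $x_0$-rational subalgebra.

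Under $S$, both spaces and their lattices are transformed by $\Ad a$. Let $\mathbf w\in\bigwedge\g$ be the wedge product of a basis of either lattice. By Poincar\'e recurrence, $|a^k\mathbf w|$ tends to infinity in neither time direction. As $a$ is diagonalizable with positive eigenvalues, $a\mathbf w=\mathbf w$. So $\mathfrak l$ and $\mathfrak n$ are almost surely balanced.

For a subspace $\mathfrak v\subset\g$ put
\[
H(\mathfrak v)=\{Y:\Ad(u(Y))\mathfrak v\text{ is graded}\}.
\]
A subspace is graded exactly when it is normalized by $\xi_0=\diag(nI_m,-mI_n)/d$, and $\Ad(u(-Z))\xi_0=\xi_0+Z$. So if $Y\in H(\mathfrak v)$, then $H(\mathfrak v)-Y$ is the intersection of $\g_+$ with the normalizer of $\Ad(u(Y))\mathfrak v$. In particular, the $z_0$-rational subspace $\mathfrak v=\Ad(u(-Y_0))\mathfrak l$ has $H(\mathfrak v)=Y_0+\mathfrak n_+$.

Given $\mathcal G_0$, the $z_0$-rational subspaces form a fixed countable family, and $Y_0$ has law $\mu_0$. By (iii), almost surely $Y_0$ lies in none of the corresponding $H(\mathfrak v)$ of codimension at least $\kappa$. Thus $\mathfrak n_+$ has codimension less than $\kappa$, and $\mathfrak n=\g$ by Lemma \ref{subalg}. So $\mathfrak l$ is a nonzero ideal, and $\mathfrak l=\g$.

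The space $W^\circ$ is determined by $\pi$. Hence for almost every $\pi$ and $\pi$-almost every $x$, no proper $x$-rational subspace contains $W^\circ$.

By Ratner's theorem \cite{Ra}, each $u(W^\circ)$-ergodic component of $\pi$ is the invariant probability measure on a closed orbit $Hg\Gamma$, for some closed subgroup $H\supset u(W^\circ)$. For almost every component we may take $x=g\Gamma$ with the property just obtained. The Zariski closure of the lattice $g^{-1}Hg\cap\Gamma$ is defined over $\mathbb Q$. By the Borel density theorem \cite[\S4.7]{Mo} it contains every unipotent element of $g^{-1}Hg$, and in particular $g^{-1}u(W^\circ)g$. So it is all of $G$. It normalizes the Lie algebra of $g^{-1}Hg$, and therefore $H=G$. Thus $\pi=m_X$.
\end{proof}

\section{Equidistribution of large finite sets}\label{equi}

\begin{theorem}\label{ld}
Let $f\in C_c(X)$ be nonnegative and nonzero, and let $0<\tau<1$ and $\epsilon>0$. There is $N$ with the following property. If $T\ge N$ and $z_1,\dots,z_N$ are $b^{-T/N}$-separated, then
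\[
\Leb\Bigl\{Y\in J:\frac1N\sum_{i=1}^Nf_T(u(Y)z_i)\le(1-\tau)m_X(f)\Bigr\}\le b^{-(\tau\kappa-\epsilon)T}.
\]
\end{theorem}

\begin{proof}
Fix $s>0$ with $\kappa-\epsilon<s<\kappa$, and take $L,C,\Phi$ from Proposition \ref{marg}. Suppose that for each $N$ there is a counterexample $T,z_1,\dots,z_N$, and let $E$ be the corresponding subset of $J$.

\medskip\noindent
\textbf{Step one}: Construction of a stationary process. Let $Y=\sum_{k\ge1}b^{-k}e_k$, with $e_k\in\mathcal D$, be uniformly distributed on $E$. Let $\theta_k\in\mathcal P(\mathcal D^{\mathbb N})$ be the conditional law of $(e_{k+1},e_{k+2},\dots)$ given $e_1,\dots,e_k$. Writing $[\,\cdot\,]$ for cylinder sets, define the entropy loss
\[
c_k=mn+\sum_{e\in\mathcal D}\theta_k[e]\log\theta_k[e]\in[0,mn].
\]
Each word of length $T$ has probability at most $b^{-mnT}/\Leb(E)$. The chain rule for entropy gives
\begin{equation}\label{cost}
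\E\sum_{k<T}c_k\le-\log\Leb(E)\le(\tau\kappa-\epsilon)T.
\end{equation}

Put $\nu_0=\frac1N\sum_i\delta_{z_i}$ and $\nu_k=u(e_k)a\nu_{k-1}$. With $Y_k$ as in Section \ref{rigid}, we have $u(Y_k)\nu_k=a^ku(Y)\nu_0$. For integers $j\ge2$ put
\[
\psi_k^j=\log\min\Bigl\{\int_A\Phi\,d(\nu_k\times\nu_k):(\nu_k\times\nu_k)(A)\ge1-\frac1j\Bigr\}\in[-1,\infty].
\]
By Proposition \ref{marg}(b), for each $M\in\mathbb N$ the diagonal of $\overline X^2$ has an open neighborhood $O_M$ such that $\Phi>M$ on $O_M\cap X^2$. Proposition \ref{marg}(a) and Markov's inequality give
\begin{equation}\label{closed}
\psi_k^j\le\psi_k^{j+1},\qquad\psi_{k\pm1}^j\le\psi_k^j+\log C,\qquad(\nu_k\times\nu_k)(O_M)\le\frac1j+\frac{b^{\psi_k^j}}M .
\end{equation}

The state $\omega_k=(e_k,\theta_k,\nu_k,(\psi_k^j)_j)$ depends only on $e_1,\dots,e_k$. It lies in a compact metrizable space if we regard $\nu_k$ as a measure on $\overline X$. Set $e_0=0$, and $\omega_k=\omega_0$ for $k<0$. Consider the law of $(\omega_{K+k})_{k\in\Z}$, where $K$ is independent of $Y$ and uniform in $\{0,\dots,T-1\}$. Let $\PP_*$ be a limit point of these laws as $N\to\infty$, with expectation $\E_*$. It is shift invariant.

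The relations \eqref{closed}, $\nu_k=u(e_k)a\nu_{k-1}$ and
\begin{equation}\label{cp}
\theta_0[e_1\dots e_l]=\prod_{k<l}\theta_k[e_{k+1}]
\end{equation}
are closed conditions, so they hold $\PP_*$-almost surely. Under $\PP_*$, the conditional law of $(e_1,e_2,\dots)$ given $\mathcal F_0$ is $\theta_0$. To see this, test against cylinder sets and continuous functions of finitely many past states. Finally, \eqref{cost} and the definition of $E$ give
\begin{equation}\label{two}
\E_*c_0\le\tau\kappa-\epsilon,\qquad\E_*\bigl[(u(Y_0)\nu_0)(f)\bigr]\le(1-\tau)m_X(f).
\end{equation}

Let $\bar c$ be the conditional expectation of $c_0$ under $\PP_*$ given the shift invariant events. These events belong to $\mathcal F_0$ modulo null sets.

\medskip\noindent
\textbf{Step two}: The cost of atoms. By \eqref{closed}, the events $B_j=\{\psi_0^j=\infty\}$ are invariant and increasing. Outside $B=\bigcup_jB_j$, the measure $\nu_0\times\nu_0$ vanishes on the diagonal of $\overline X^2$. So outside $B$, $\nu_0$ is a probability measure on $X$ without atoms. We claim that
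\begin{equation}\label{atom}
\E_*[1_B\,\bar c\,]\ge s\,\PP_*(B).
\end{equation}

Fix $j$ and omit it from the notation. Return to the original process for some $N\ge j$. The diagonal has mass $1/N$ and can be discarded, so Proposition \ref{marg}(c) gives $\psi_0=O(T/N)$.

Fix $e_1,\dots,e_k$, and integrate Proposition \ref{marg}(d) over a set $A$ realizing $\psi_k$. Translates of $A$ are admissible for $\psi_{k+L}$. So the uniform mean of $b^{\psi_{k+L}}$ over the next $L$ digits is at most $\frac12b^{\psi_k-sL}+C$. This is at most $b^{\psi_k-sL}$ if $\psi_k\ge R_0:=sL+\log(2C)$.

For every probability vector $(p_i)$ and real numbers $h_i$, Jensen's inequality gives $\sum p_i(h_i-\log p_i)\le\log\sum b^{h_i}$. Apply this to the conditional law of the next $L$ digits. On $\{\psi_k\ge R_0\}$ we obtain
\begin{equation}\label{gibbs}
\E[\psi_{k+L}-\psi_k\mid e_1,\dots,e_k]\le\E[c_k+\dots+c_{k+L-1}-sL\mid e_1,\dots,e_k].
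\end{equation}

For $R\ge R_0$, let $\chi$ be $0$ below $R$, $1$ above $2R$, and linear in between. Let $\Psi(x)=\int_{-\infty}^x\chi$. By \eqref{closed},
\[
\Psi(\psi_{k+L})-\Psi(\psi_k)\le\chi(\psi_k)(\psi_{k+L}-\psi_k)+(L\log C)^2/R .
\]
The sum of the left side over $k<T$ is at least $-\sum_{k<L}\Psi(\psi_k)=-O(T/N)$. Take expectations, use \eqref{gibbs}, divide by $T$ and pass to the limit. This gives
\[
\E_*\bigl[\chi(\psi_0)(c_0+\dots+c_{L-1}-sL)\bigr]\ge-(L\log C)^2/R .
\]
Let $R\to\infty$. Since $B_j$ is invariant, we get $\E_*[1_{B_j}\bar c\,]\ge s\,\PP_*(B_j)$. Letting $j\to\infty$ proves \eqref{atom}.

\medskip\noindent
\textbf{Step three}: Conclusion. By \eqref{cp} and the ergodic theorem,
\[
-\tfrac1l\log\theta_0[e_1\dots e_l]\to mn-\bar c\qquad\PP_*\text{-almost surely}.
\]
Conditioning on $\mathcal F_0$, we see that almost surely $\theta_0$ has exact dimension $mn-\bar c$ in the $b$-adic metric. The coding map $\mathcal D^{\mathbb N}\to J$ sends $\theta_0$ to $\mu_0$, and taking preimages under it preserves Hausdorff dimension. So $\mu_0$ vanishes on sets of dimension less than $mn-\bar c$.

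The event $\Omega'=\{\bar c<\kappa\}\setminus B$ is invariant, so conditioning on it does not change $\mu_0$. If $\PP_*(\Omega')>0$, Theorem \ref{rig} therefore applies to $\PP_*(\,\cdot\mid\Omega')$. In any case \eqref{two} gives
\[
\PP_*(\Omega')\,m_X(f)\le(1-\tau)m_X(f),
\]
so $1-\PP_*(\Omega')\ge\tau$. By \eqref{atom},
\[
\E_*c_0=\E_*\bar c\ge s\,(1-\PP_*(\Omega'))\ge s\tau>\tau\kappa-\epsilon .
\]
This contradicts \eqref{two}.
\end{proof}

\section{Applications}

\subsection{Nonimprovability}
For $f$ and $\tau$ as in Theorem \ref{ld} and $z\in X$, put
\[
E_{f,\tau}(z)=\Bigl\{Y\in M_{m,n}:\limsup_{T\to\infty}f_T(u(Y)z)<(1-\tau)m_X(f)\Bigr\}.
\]

\begin{proposition}\label{dims}
\begin{enumerate}
\item For each $\epsilon>0$ there is $N$ such that
\[
\dim_P\bigcap_{i=1}^NE_{f,\tau}(z_i)\le mn-\tau\kappa+\epsilon
\]
for all distinct $z_1,\dots,z_N\in X$.
\item $\dim_PE_{f,\tau}(z)<mn$ for every $z\in X$.
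\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $N$ from Theorem \ref{ld}. After translating the base points, it suffices to consider $Y\in J$. The intersection is then the union over $q\in\mathbb N$ of the sets
\[
F_q=\{Y\in J:f_T(u(Y)z_i)\le(1-\tau)m_X(f)-1/q\text{ for all }i\text{ and }T\ge q\}.
\]
By uniform continuity of $f$, there is $r>0$ such that, for all $T\ge q$, the $rb^{-T}$-neighborhood of $F_q$ in $J$ lies in the set estimated in Theorem \ref{ld}. The $z_i$ are $b^{-T/N}$-separated for large $T$. So $F_q$ has upper box dimension at most $mn-\tau\kappa+\epsilon$.

(2) Take $N$ from Theorem \ref{ld} for $\epsilon=\tau\kappa/2$, and put
\[
D_T=\{Y\in J:f_T(u(Y)z)\le(1-\tau)m_X(f)\}.
\]
Choose $A_1,\dots,A_N$ independently and uniformly in $[-1,1]^{mn}$. The map $A\mapsto u(A)z$ is locally bi-Lipschitz. So the lattices $u(A_i)z$ fail to be $b^{-T/N}$-separated with probability $O_z(b^{-mnT/N})$.

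Compute the expected volume of $\{Y\in J:Y+A_i\in D_T\text{ for all }i\}$ in two ways. This gives
\[
\bigl(2^{-mn}\Leb(D_T)\bigr)^N\le b^{-\tau\kappa T/2}+O_z(b^{-mnT/N}).
\]
So $\Leb(D_T)$ decays exponentially, at a rate independent of $z$. We conclude as in (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}]
Fix a nonzero $f\ge0$ and $\tau'\in(\tau,1)$. By Proposition \ref{dims}(1), there is $N$ such that the sets $E_{f,\tau'}(z)$ for any $N$ distinct points $z$ have $\mu$-null intersection. Hence
\[
\sum_{z\in X}\mu(E_{f,\tau'}(z))\le N-1,
\]
and only countably many terms are nonzero. If $\tau=0$, all terms vanish by Proposition \ref{dims}(2). Now let $\tau'$ run through the rationals in $(\tau,1)$, and $f$ through a countable uniformly dense family.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{inter}]
The lattices with no nonzero vector of norm at most $\sigma$ form an open neighborhood $K_\sigma$ of $\Z^d$. If $Y\in\DI_\sigma$, then $a_tu(Y)\Z^d\notin K_\sigma$ for all large $t$.

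To $(r,A)$ associate $z=a_{r^{1/d}}^{-1}u(A)\Z^d$. This map is countable-to-one, and
\[
a_tu(rY+A)\Z^d=a_{tr^{1/d}}u(Y)z .
\]
Take a nonzero $f\ge0$ supported in $K_\sigma$. Then $rY+A\in\DI_\sigma$ implies $f_T(u(Y)z)\to0$. So Theorem \ref{main} follows from Theorem \ref{dyn}.

Taking $r=1$, we see that $\DI_\sigma-A\subset E_{f,\tau}(u(A)\Z^d)$ for all $\tau<1$. The lattices $u(A_i)\Z^d$ in Theorem \ref{inter} are distinct. So that theorem follows from Proposition \ref{dims}(1), with $\tau$ close to $1$.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{sharp}(2)]
Badly approximable matrices lie in $\DI$ (see \cite{DS} and \cite[\S1]{KM}), and they form a winning set \cite{Sc}. So a countable intersection of translates of this set has full Hausdorff dimension. Apply Frostman's lemma.
\end{proof}

For part (1) we combine Khintchine's construction of singular systems with a counting argument. Singularity is preserved by transposition, so we assume $m\ge2$.

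Let $\delta_t(Y)$ be the least norm of a nonzero vector in the lattice
\[
a_tu(Y)\Z^d=\{(t^n(Yq+p),t^{-m}q)\}
\]
or in its dual $\{(t^{-n}p,t^m(q-Y^{\mathsf T}p))\}$. By Mahler's criterion, $Y$ is singular if $\delta_t(Y)\to0$. For a continuous, eventually constant function $\beta:[1,\infty)\to(0,\infty)$, put
\[
\Sigma(\beta)=\{Y:\delta_t(Y)<\beta(t)\text{ for all }t\ge1\}.
\]

\begin{lemma}\label{branch}
Let $Y_*$ be a rational matrix, and let $\mathcal A$ be a finite set of rational matrices with $Y_*+\mathcal A\subset\Sigma(\beta)$. Let $U$ be a neighborhood of $Y_*$ and $0<\eta<1$. For all large $R$ there is a finite set $F\subset U$ of rational matrices, at mutual distances at least $R^{-d}$, such that
\[
F+\mathcal A\subset\Sigma(\beta),\qquad\#F\gg R^{d(mn-\kappa)-m\eta}.
\]
The implied constant does not depend on $R$.
\end{lemma}

\begin{proof}
Let $Q$ be a common denominator for $Y_*$ and $\mathcal A$. Put $\beta_0=\inf\beta$ and $\zeta=\eta/n$. Choose $t_0\ge1$ with $Qt_0^{-m}<\beta_0$. Then choose $r$ such that $B_{2r}(Y_*)\subset U$ and
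\[
\delta_t(Y+A)<\beta(t)\quad\text{for }t\le t_0,\ Y\in B_{2r}(Y_*),\ A\in\mathcal A .
\]
Let $P$ be the box of those $Y\in B_r(Y_*)$ whose first column is within $R^{-n-\eta}$ of that of $Y_*$.

Suppose the dual of $a_Ru(Y)\Z^d$ has a nonzero vector of norm at most $R^{-\zeta}$. Then there is $p\in\Z^m$ with $0<\|p\|\le R^{n-\zeta}$ such that $Y^{\mathsf T}p$ is within $R^{-m-\zeta}$ of $\Z^n$. Treating the columns of $Y$ separately, we see that for given $p$ this happens on a proportion
\[
\ll R^{-n(m+\zeta)}\,R^{n+\eta}/\|p\|
\]
of $P$. As $m\ge2$, we have $\sum_p\|p\|^{-1}\ll R^{(n-\zeta)(m-1)}$. So the total proportion is $\ll R^{\eta-(d-1)\zeta}$, which tends to $0$.

By transference, the lattice $a_Ru(Y)\Z^d$ has covering radius $\ll R^\zeta$ for $Y$ in at least half of $P$. It then contains a vector with
\[
R^n\|Yq+p\|\le R^{-m}\|q\|\ll R^\zeta,\qquad q\ne0 .
\]
Hence there is a rational $Y'$ with $\|Y'-Y\|\le2R^{-d}$ and $Y'q+p=0$.

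We check that $Y'+A\in\Sigma(\beta)$ for $A\in\mathcal A$ and large $R$. Let $t_1=cR^{1+\zeta}$, where $2Qc^n<\beta_0$.
\begin{itemize}
\item For $t\le t_0$, the inequality holds by the choice of $r$.
\item For $t_0\le t\le t_1$, the denominator vector $(Q,0,\dots,0)$ gives
\[
\delta_t(Y'+A)\le\max(2Qt^nR^{-n-\eta},Qt^{-m})<\beta_0 .
\]
\item For $t\ge t_1$, the denominator vector $Qq$ gives
\[
\delta_t(Y'+A)\le Q\|q\|t_1^{-m}\ll R^{-(m-1)\zeta},
\]
which is less than $\beta_0$ for large $R$.
\end{itemize}

Let $F$ be a maximal set of such $Y'$ at mutual distances at least $R^{-d}$. The balls of radius $3R^{-d}$ around $F$ cover half of $P$. So $\#F\gg R^{dmn-m(n+\eta)}=R^{d(mn-\kappa)-m\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(1)]
We construct finite sets $F_j$ and $\mathcal A_j$ of rational matrices, and functions $\beta_j$, with $F_j+\mathcal A_j\subset\Sigma(\beta_j)$. Start with $F_1=\mathcal A_1=\{0\}$ and $\beta_1=2$. Stage $j\ge2$ has three parts.

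First, $\delta_t\to0$ at every rational matrix. So we can choose $\beta_j\le\beta_{j-1}$, eventually at most $1/j$, with $F_{j-1}+\mathcal A_{j-1}\subset\Sigma(\beta_j)$.

Second, the dual lattice shows that $\delta_t\to0$ uniformly on the matrices with a given rational first row. So $\Sigma(\beta_j)$ is relatively open among those matrices. As $m\ge2$, we can replace each point of $\mathcal A_{j-1}$ by two nearby rational matrices with the same first row. This gives $\mathcal A_j$ with $F_{j-1}+\mathcal A_j\subset\Sigma(\beta_j)$.

Third, replace each point of $F_{j-1}$ by the set given by Lemma \ref{branch}, with $\eta=1/j$ and a common large $R=R_j$. This gives $F_j$. We may assume that its points are at mutual distances at least $R_j^{-d}$, and that each point of $F_{j-1}$ has at least $R_j^{d(mn-\kappa)-2m/j}$ successors.

Choose the neighborhoods so small that all later descendants of a point of stage $j$ stay within $r_j$ of it. Here $r_j\to0$, and $10r_j$ is less than $R_j^{-d}$ and less than all distances within $\mathcal A_j$. Then $F_j$ and $\mathcal A_j$ converge to compact sets $F$ and $\mathcal A$, and $\mathcal A$ is uncountable. On $F+\mathcal A$ we have $\delta_t\le\beta_j(t)$ for all $j$ and $t$, so $F+\mathcal A\subset\Sing$.

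Define $\mu$ on $F$ by dividing mass equally among successors. For $Y\in F$,
\[
\mu\bigl(B_{R_j^{-d}/2}(Y)\bigr)\le R_j^{-d(mn-\kappa)+2m/j}.
\]
Hence $\dim_P\mu\ge mn-\kappa$. Theorem \ref{main} forces equality.
\end{proof}

\begin{remark}\label{fold}
For the density statement in Theorem \ref{dyn}, the threshold is also sharp when $m=n=1$. The folding lemma \cite{PS} says that if $p/q=[0;c_1,\dots,c_r]$ with $r$ even and $c_r\ge2$, then for integers $k\ge2$
\[
\frac pq+\frac1{kq^2}=[0;c_1,\dots,c_r,k-1,1,c_r-1,c_{r-1},\dots,c_1].
\]
Let $S_0=\{5\}$ and $S_j=\{kP_j^2:M_j\le k<2M_j\}$, where $P_j$ is the product of the elements of $S_{j-1}$ and $M_j=P_j^j$. Starting from $2/5=[0;2,2]$, we see that no number $2/5+\sum_{j\ge1}1/q_j$ with $q_j\in S_j$ has a partial quotient equal to $3$. Such numbers have non-dense orbits \cite[\S2]{EFS}.

Choose the $q_j$ with odd $j$ independently and uniformly. The $M_j$ values of $1/q_j$ are at mutual distances at least $M_j^{-2-o(1)}$. So the law of the sum over odd $j$ has packing dimension at least $1/2$. The remaining terms give uncountably many translates of this measure that are carried by non-dense orbits.
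\end{remark}

\end{document}
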